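\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{otherthm}{Theorem}[section]
\newtheorem{lemma}[otherthm]{Lemma}
\newtheorem{proposition}[otherthm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[otherthm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[otherthm]{Remark}
\newtheorem{question}[otherthm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\qand}{\quad\text{and}\quad}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
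\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Mixing and rigidity near the identity]{On Mixing and Rigidity of Conservative Surface Maps near the Identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The identity of the disk can be perturbed, among smooth area-preserving diffeomorphisms, into a weakly mixing map (Anosov--Katok) or into a map of positive metric entropy (Berger--Turaev). We prove that it cannot be perturbed into a mixing map, nor into an ergodic map of positive entropy. The same holds on the sphere and on the annulus, and near every rotation. This follows from a dichotomy that needs no twist, genericity or arithmetic assumption: a conservative map close to the identity either has periodic KAM curves filling a set of positive area, or has iterates converging to the identity in the $C^\infty$ topology. The proof involves local models resembling those by which Berger and Bochi produced robustly non-ergodic maps. By the same method we show that no Riemannian metric $C^\infty$-close to the round metric of the two-sphere has an ergodic geodesic flow.
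\end{abstract}

\subjclass[2020]{37E30; 37A25, 37E40, 37J40, 53D25}
\keywords{Mixing, rigidity, KAM theorem, isochronous flow, pseudo-rotation, geodesic flow.}

\maketitle
\tableofcontents

\section*{Introduction}

There is a cheap way of bringing a dynamical system close to the identity: if it is the time-one map of a flow, take a smaller time. Mixing and the Bernoulli property survive this operation. Now every compact connected manifold of dimension at least three carries a volume-preserving Bernoulli flow \cite{HPT}, and closed orientable surfaces of positive genus carry mixing area-preserving flows \cite{Ko}. So on these manifolds an arbitrarily small perturbation of the identity can stir the whole space.

On the sphere, the closed disk and the closed annulus the trick fails, because every area-preserving flow has a first integral. From now on $S$ is one of these three surfaces, and $\Diff^\infty_\Leb(S)$ is its group of smooth \emph{conservative} (area-preserving) diffeomorphisms. This group contains Bernoulli maps, as Katok showed \cite{Ka2}, but his examples are not small perturbations of the identity.

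A good deal of complexity is nevertheless known to occur near the identity. Anosov and Katok \cite{AK} found ergodic, and even weakly mixing, maps there; their entropy is zero. Herman \cite{He} conjectured that positive metric entropy occurs as well, and Berger and Turaev \cite{BT} proved it; their chaos is confined to a small island. Berger, Gourmelon and Helfter \cite{BGH} obtained diffeomorphisms of the annulus which are arbitrarily close to the identity and Bernoulli, but for a smooth area form that depends on the map. These works leave the following problem open.

\begin{question}\label{q.main}
Is the identity of $S$ a $C^\infty$-limit of conservative Bernoulli diffeomorphisms? Is it at least a limit of mixing ones, or of ergodic ones with positive entropy?
\end{question}

We answer all of these in the negative:

\begin{theorem}\label{t.nomix}
There is an open set $\cU\subset\Diff^\infty_\Leb(S)$, containing the identity and all rotations, such that for every $f\in\cU$:
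\begin{enumerate}
\item $f$ is not topologically mixing, and so it is neither mixing nor Bernoulli;
\item the Lyapunov exponents of $f$ vanish on a set of positive area;
\item if $f$ is ergodic, or only transitive, then its topological entropy is zero.
\end{enumerate}
\end{theorem}

\begin{remark}
By \cite{AK}, mixing cannot be replaced by weak mixing. Fayad and Katok \cite{FKa} asked whether the disk carries a smooth conservative mixing map of zero entropy. Theorem~\ref{t.nomix} shows that there is none near the rotations. It does not decide their question outside $\cU$.
\end{remark}

Behind Theorem~\ref{t.nomix} are two obstructions to mixing, of opposite nature.

\begin{definition}[Twisting and rigid maps]
A map $f\in\Diff^\infty_\Leb(S)$ is \emph{twisting} if some iterate $f^n$ leaves invariant a closed annulus and, inside it, each member of a family of disjoint essential $C^1$ curves such that:
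\begin{itemize}
\item the union of the curves has positive area;
\item their rotation numbers, for a lift of $f^n$, are irrational and pairwise distinct.
\end{itemize}
The map $f$ is \emph{rigid} if $f^{n_j}\to\id$ in the $C^\infty$ topology for some $n_j\to\infty$.
\end{definition}

\begin{theorem}[Dichotomy]\label{t.dicho}
There is an open set $\cU\subset\Diff^\infty_\Leb(S)$, containing all rigid maps, such that every $f\in\cU$ is either twisting or rigid, and not both.
\end{theorem}

In particular every $f\in\cU$ with positive topological entropy is twisting. Near the identity, chaos always coexists with KAM curves.

Let us compare Theorem~\ref{t.dicho} with earlier results. Invariant curves are classically obtained from a twist condition \cite{Mo}, or from a Diophantine condition, as in Herman's last geometric theorem \cite{FKr1}. Rigidity has been studied for pseudo-rotations, which on the disk are the conservative maps with a single periodic point. Bramham \cite{Br} proved that they are $C^0$-rigid if the rotation number is sufficiently Liouvillean. Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} weakened this condition, and showed that analytic pseudo-rotations are never topologically mixing.

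The closest result we know of was announced by Avila and Krikorian (see \cite{FKr2}): a smooth pseudo-rotation of the disk close enough to a rotation is almost reducible, that is, it has conjugates arbitrarily close to a rotation. We do not use this result. Theorem~\ref{t.dicho} makes no assumption on periodic points, and this is what Question~\ref{q.main} requires, since a smooth surface diffeomorphism of positive entropy has infinitely many of them.

\medskip

Our local models resemble those by which Berger and Bochi \cite{BB} construct robustly non-ergodic maps, in their study of emergence. They consider maps of the form
\begin{equation}\label{e.BB}
h\circ R_{t\Omega}\circ h^{-1},\qquad\text{where } R_\Omega(\theta,I)\coloneqq(\theta+\Omega(I),I).
\end{equation}
However distorted the conjugacy $h$ is, this map is close to the identity when $t$ is small. The KAM theorem, applied in the distorted coordinates, then passes its invariant curves on to its perturbations. We show that this mechanism cannot be avoided: \emph{every non-rigid map near the identity has an iterate which, on some annulus, is a perturbation of a map \eqref{e.BB} small enough for the KAM theorem to apply.}

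In \cite{BB} one chooses first $h$, then $t$, and finally the size of the perturbation. Here all three are imposed by the map, so they have to be compared. A map at distance $\eta$ from the identity agrees with the time-$\eta$ map of a flow up to a high power of $\eta$. If the period function of this flow is not extremely flat, we find a model \eqref{e.BB} whose distortion is polynomial in $1/\eta$, and KAM applies. Otherwise we show that the flow is nearly periodic on the whole surface. In that case some iterate of the map is much closer to the identity, and we start again. The distortion lost at each round is bounded by a fixed power, while the precision gained is a power that we are free to choose, so the process can go on forever.

\medskip

The same method applies to geodesic flows. The two-sphere carries smooth metrics with ergodic geodesic flow \cite{Do}; these have regions of negative curvature. Knieper and Weiss \cite{KW} asked whether ergodicity, or positive Liouville entropy, is possible in positive curvature (see also \cite[Problem~9.9]{Sc}). Positive Liouville entropy was recently obtained in every $C^\infty$-neighborhood of the round metric \cite{PLE}. Ergodicity cannot be obtained there:

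\begin{theorem}\label{t.geod}
Consider a Riemannian, or reversible Finsler, metric on the two-sphere which is sufficiently $C^\infty$-close to the round one. Then either its geodesic flow is periodic, or it has invariant tori filling a set of positive Liouville measure. In both cases the flow is neither ergodic nor transitive.
\end{theorem}

\begin{remark}
Reversibility is necessary, since Katok \cite{Ka1} constructed non-reversible Finsler metrics with ergodic geodesic flow arbitrarily close to the round metric.
\end{remark}

\begin{question}
Our proofs need smallness only in the $C^r$ topology for some finite $r$, which we have not tried to estimate. What is the least possible $r$?
\end{question}

\subsection*{Organization of the paper}
In Section~\ref{s.twist} we deduce from the classical twist theorem a version with polynomial constants. Section~\ref{s.flows} contains the main new ingredient, a quantitative dichotomy for Hamiltonian flows. In Section~\ref{s.avg} we approximate maps by flows. Theorems~\ref{t.nomix} and~\ref{t.dicho} are proved in Section~\ref{s.iter}, and Theorem~\ref{t.geod} in Section~\ref{s.geod}. Appendix~\ref{s.app} lists the standard inequalities that we use.

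\subsection*{Notation}
Let $\T\coloneqq\R/\Z$. We realize $S$ as the unit sphere $\Sph$, a closed hemisphere, or $\T\times[0,1]$. Thus $S$ is a domain with geodesic boundary in a closed surface $\hat S$ (a round sphere or a flat torus) with area form $\omega$. We embed $\hat S$ isometrically in a Euclidean space, which gives a meaning to $g-\id$ and to the $C^k$ norms $\|\cdot\|_k$. Note that $\|g\|_1\ge1$ when $g$ is conservative. The Hamiltonian field $X$ of a function $H$ is defined by $i_X\omega=dH$.

The letter $C$ denotes constants which may depend on the orders of differentiability in use, but not on the parameters $\eta$, $N$, $L$. In an exponent, $O(1)$ denotes a nonnegative \emph{absolute} constant. In particular it never depends on the order $r$ which appears from Section~\ref{s.avg} on.

\section{Invariant curves of maps with small twist}\label{s.twist}

An embedding $G\colon\T\times[-\ell,\ell]\to\T\times\R$ is \emph{exact} if $G^*(I\,d\theta)-I\,d\theta$ is an exact form. We recall the twist theorem:

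\begin{otherthm}[Moser \cite{Mo}, P\"oschel \cite{Po}]\label{t.KAM}
There are an integer $k_0\ge2$ and a number $\kappa>0$ with the following property. Let $G\colon\T\times[-2,2]\to\T\times\R$ be a smooth exact embedding which is $\kappa$-close to $(\theta,y)\mapsto(\theta+y,y)$ in the $C^{k_0}$ norm. Then $G$ has a family of disjoint invariant $C^1$ graphs, with pairwise distinct irrational rotation numbers, whose union has positive area.
\end{otherthm}

We call such a family a \emph{KAM family}.

\begin{lemma}\label{l.twist}
Let $L$ be large and $\ell\ge1/L$. Let $\Omega\in C^\infty([-\ell,\ell])$ satisfy $\|\Omega\|_{k_0+1}\le L$ and $|\Omega'(0)|\ge1/L$. If $G$ is a smooth exact embedding of $\T\times[-\ell,\ell]$ and $\|G-R_\Omega\|_{k_0}\le L^{-11}$, then some iterate of $G$ has a KAM family.
\end{lemma}

\begin{proof}
Let $n\coloneqq\lceil L^4\rceil$ and $\rho\coloneqq1/(n\Omega'(0))$, so that $L^{-6}\le|\rho|\le L^{-3}$. Let $y_0\in[0,1)$ be congruent to $n\Omega(0)$ modulo $1$. We use the coordinate $y\in[-3,3]$ given by $I=\rho(y-y_0)$, and write $R$ for $R_\Omega$.

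Since $n\rho^2L\le1/L$, Taylor's formula shows that $R^n$ is $C/L$-close to $(\theta+y,y)$ in the $C^{k_0+1}$ norm. It also shows that the maps $R^j$, $|j|\le n$, are bounded in that norm. In the new coordinates, $v\coloneqq R^{-1}\circ G$ is $CL^{-5}$-close to the identity in the $C^{k_0}$ norm. Hence so are the maps $v_j\coloneqq R^{-j}\circ v\circ R^j$ for $0\le j<n$. We have $G^n=R^n\circ v_{n-1}\circ\dots\circ v_0$. By \eqref{e.prod}, this map is defined for $|y|\le2$ and is $C/L$-close to $(\theta+y,y)$ in the $C^{k_0}$ norm. It is exact, so Theorem~\ref{t.KAM} applies.
\end{proof}

\section{Twist versus periodicity for Hamiltonian flows}\label{s.flows}

\emph{In this section $H$ is a smooth function on $\hat S$, constant on each component of $\partial S$, whose Hamiltonian field $X$ satisfies:}
\begin{equation}\label{e.standing}
\max_S|X|\ge\tfrac12\qand \|X\|_k\le C_kN^k\quad\text{for all }k\ge0.
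\end{equation}
The number $N$ is assumed to be large, in terms only of the constants $C_k$ with $k\le k_1\coloneqq k_0+10$. The flow $(\phi^t)_t$ of $X$ preserves $S$ and $\partial S$.

A \emph{chart of size $L$} is an embedding $\Phi\colon\T\times[-\ell,\ell]\to\hat S$, with $1/L\le\ell\le1$, such that:
\begin{itemize}
\item $\Phi^*\omega=d\theta\wedge dI$, and $H\circ\Phi$ is a function of $I$, with derivative $\Omega$;
\item the $C^{k_0+4}$ norms of $\Phi$, $\Phi^{-1}$ and $\Omega$ are at most $L$.
\end{itemize}
On the image of a chart we have $\phi^t=\Phi\circ R_{t\Omega}\circ\Phi^{-1}$, as in \eqref{e.BB}. Our goal is the following:

\begin{proposition}\label{p.flow}
There are absolute constants $c_1,c_2\ge10$ with the following property. Let $\Lambda\coloneqq N^{c_1}$ and $L\ge\Lambda$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a chart of size $L^{c_2}$, with image in the interior of $S$, such that $|\Omega'(0)|\ge L^{-c_2}$;
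\item[(b)] $X$ has at most two zeros in $S$, and there is $T_0\in[1/\Lambda,\Lambda]$ such that, on $S$,
\[
\|\phi^{T_0}-\id\|_0\le\Lambda/L\qand\|\phi^t\|_k\le C\Lambda^k\quad\text{for all }|t|\le T_0,\ k\ge1 .
\]
\end{enumerate}
\end{proposition}

It is essential that the last bound does not involve $L$.

\subsection{Action-angle coordinates}

Periodic orbits are understood to be non-constant. A periodic orbit $\gamma$ belongs to a local family $(\gamma_E)_E$, parametrized by the value $E$ of $H$. We denote by $T$ the minimal period, by $T'$ and $T''$ its derivatives with respect to $E$, and we put $\sigma(\gamma)\coloneqq\min_\gamma|X|$. Since $\dot\gamma$ has zero mean in the ambient space and $|\ddot\gamma|\le CN|\dot\gamma|$, we have $1\le CNT$. In particular:
\begin{equation}\label{e.minperiod}
T\ge N^{-2}.
\end{equation}
Let $V\coloneqq\nabla H/|\nabla H|^2$.

\begin{lemma}\label{l.chart}
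Let $L\ge N$ and let $\gamma\subset S$ be a periodic orbit with $T\le L$ and $\sigma(\gamma)\ge1/L$. Then $\gamma=\Phi(\T\times\{0\})$ for a chart $\Phi$ of size $L^{O(1)}$. If moreover $\max(|T'|,|T''|)\ge1/L$ at $\gamma$, then alternative \textup{(a)} holds, for a suitable absolute constant $c_2$.
\end{lemma}

\begin{proof}
On the $L^{-3}$-neighborhood of $\gamma$ we have $|\nabla H|\ge1/(2L)$, and so $\|V\|_{k_1}\le L^{O(1)}$ there. Let $(\psi^e)_e$ be the flow of $V$, and put:
\[
\Psi(t,e)\coloneqq\psi^e(\gamma(t)),\qquad t\in\R/T(\gamma)\Z,\quad|e|\le L^{-c}.
\]
If the absolute constant $c$ is large enough, then $\Psi$ takes values in that neighborhood, and by Gronwall's lemma its derivatives up to order $k_1$ are at most $L^{O(1)}$. It is injective because $H\circ\Psi=H(\gamma)+e$.

Write $\Psi^*\omega=\nu\,dt\wedge de$. Then $\nu(t,0)=1$ and $\partial_e\log\nu=\dv V$, so $1/2\le\nu\le2$. In these coordinates $X=\nu^{-1}\partial_t$, and the period function is $T=\oint\nu\,dt$. The chart is given by:
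\[
\theta\coloneqq\frac1T\int_0^t\nu\,dt\qand I\coloneqq\int_0^eT\,de .
\]
We have $\Omega=1/T$. The required bounds follow from those on $\Psi$ and $\nu$, together with \eqref{e.minperiod}.

Now let us prove the second assertion. A curve $e\mapsto\Psi(t,e)$ is short and $H$ increases along it, so it meets $\partial S$ at most once, and transversally. Since $S$ is invariant, one of the two halves $\{e>0\}$, $\{e<0\}$ lies in the interior of $S$. As $\|T\|_3\le L^{O(1)}$, this half contains an interval of length $L^{-O(1)}$ on which either $|T'|\ge1/(2L)$ throughout, or $|T''|\ge1/(2L)$ throughout. In both cases $|T'|\ge L^{-O(1)}$ at one of the two points which trisect the interval. We center the chart at that point, shrink it, and use $\Omega'=-T'/T^3$.
\end{proof}

The identity $\partial_e\log\nu=\dv V$ also gives, for every smooth function $F$:
\begin{equation}\label{e.derivative}
\frac{d}{dE}\oint_{\gamma_E}F\,dt=\oint_{\gamma_E}\dv(FV)\,dt .
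\end{equation}

\subsection{Slow points on periodic orbits}

Put $P\coloneqq N^2$. We say that a zero $p\in\hat S$ of $X$ is \emph{strong} if $|\det DX(p)|\ge P^{-2}/2$. An orbit of moderate period can slow down only near such a point:

\begin{lemma}\label{l.slow}
Distinct strong zeros are at distance at least $P^{-6}$. If $x$ lies on a periodic orbit of period $T\le P$ and $|X(x)|\le P^{-13}$, then there is a strong zero at distance at most $P^4|X(x)|$ from $x$.
\end{lemma}

\begin{proof}
In a Darboux chart of fixed size centered at a given point, write:
\[
X(z)=v+Az+w(z),\qquad \operatorname{tr}A=0,\quad\|A\|\le P,\quad w(0)=0,\quad\|Dw(z)\|\le P^2|z| .
\]
If the point is a strong zero, then $|X(z)|\ge|z|/(2P^3)-P^2|z|^2$. This gives the first assertion.

Now center the chart at $x$, and suppose that $|\det A|\le P^{-2}$. Since $A^2=-(\det A)\,\mathrm{Id}$, we have $\|e^{tA}\|\le2P^2$ for $|t|\le P$. The orbit of $x$ satisfies:
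\[
z(t)=\int_0^te^{(t-s)A}\big(v+w(z(s))\big)\,ds .
\]
As long as $|z|\le4P^3|v|$, we have $|w(z)|\le16P^8|v|^2\le|v|/2$, and hence $|z|\le3P^3|v|$. So these bounds hold up to time $T$.

Let $B\coloneqq\int_0^Te^{sA}ds$. From $z(T)=0$ we get $|Bv|\le32P^{10}T|v|^2$. On the other hand, the eigenvalues $\pm\mu$ of $TA$ are real or imaginary, with $|\mu|\le1$. Hence:
\[
\det B=T^2\Big(\frac{\sinh(\mu/2)}{\mu/2}\Big)^2\ge\frac{T^2}2,\qquad\text{and so}\qquad
|Bv|\ge\frac{\det B}{\|B\|}|v|\ge\frac{T|v|}{4P^2}.
\]
As $v\neq0$, it follows that $|v|\ge P^{-12}/128$, which is false.

Therefore $|\det A|>P^{-2}$ and $\|A^{-1}\|\le P^3$. The map $z\mapsto-A^{-1}(v+w(z))$ is a contraction of the ball of radius $2P^3|v|$. Its fixed point is a zero of $X$, at which $\det DX$ differs from $\det A$ by at most $CP^{-7}$. So this zero is strong.
\end{proof}

In particular there are at most $CP^{12}$ strong zeros.

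Near each strong zero $p$ we choose Morse coordinates. A linear map, which like its inverse has norm at most $P^{O(1)}$, puts the Hessian of $H$ in standard form. Then a dilation by a factor $P^{O(1)}$ makes the rescaled function $C^{10}$-close to this quadratic form, and the Morse lemma applies with uniform constants. We obtain pairwise disjoint neighborhoods $U_p=\{a^2+b^2\le\rho_0^2\}$, with $\rho_0=P^{-O(1)}$, on which:
\[
H=H(p)+ab\quad(\text{\emph{saddle}})\qquad\text{or}\qquad H=H(p)\pm(a^2+b^2)\quad(\text{\emph{center}}).
\]
The change of coordinates and its inverse have $C^4$ norms at most $P^{O(1)}$. Thus $\omega=\pm\nu\,da\wedge db$, where $\nu\ge P^{-O(1)}$ and $\|\nu\|_3\le P^{O(1)}$.

\subsection{Passages near saddles}

It is classical that the logarithmic divergence of the period at a saddle creates twist (see e.g.\ \cite{Kn}). Our orbits may visit many saddles, whose contributions to $T'$ might cancel. So we look at $T''$ instead, to which they all contribute with the same sign.

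\begin{lemma}\label{l.saddle}
There is an absolute constant $c_3\ge1$ with the following property. Let $\gamma$ be a periodic orbit with $T\le P$ and $|T''|\le1$. Then either $\gamma\subset U_p$ for some strong center $p$, or $\sigma(\gamma)\ge P^{-c_3}$.
\end{lemma}

\begin{proof}
The neighborhoods of the centers are invariant, so we may assume that $\gamma$ is disjoint from them. For each strong saddle $p$, take a bump function $\chi_p$ supported in the interior of $U_p$, equal to $1$ where $a^2+b^2\le\rho_0^2/4$, and with $\|\chi_p\|_3\le P^{O(1)}$. Let $\chi\coloneqq\sum_p\chi_p$. Then:
\[
T(E)=\oint_{\gamma_E}(1-\chi)\,dt+\sum_p\oint_{\gamma_E}\chi_p\,dt .
\]
By Lemma~\ref{l.slow}, $|X|\ge P^{-O(1)}$ on $\gamma\cap\supp(1-\chi)$. Applying \eqref{e.derivative} twice, we see that the second derivative of the first term has modulus at most $P^{O(1)}$.

Suppose that $\gamma$ meets $\supp\chi_p$. Then $e=e_p\coloneqq E-H(p)$ is nonzero, because separatrices are not periodic. So $\gamma$ and the nearby orbits contain one or both branches of the hyperbola $ab=e$ in $U_p$. Changing the sign of $a$ or $b$ does not affect second derivatives in $e$, so we may assume that the branch lies in the first quadrant. Let $D\coloneqq\chi_p\nu$, extended by zero. The contribution of the branch is $\tau(e)=\int_0^\infty D(a,e/a)\,da/a$. Differentiating twice and substituting $b=e/a$, we get:
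\[
\tau''(e)=\frac1{e^2}\int_0^{\rho_0}\partial_b^2D(e/b,b)\,b\,db .
\]
If we replace the first argument $e/b$ by $0$, the integral changes by at most $e\|D\|_3$ and becomes $\int_0^{\rho_0}\partial_b^2D(0,b)\,b\,db=\nu(0,0)$. Hence:
\[
\tau''(e)\ge\frac{\nu(0,0)}{e^2}-\frac{\|D\|_3}{e}\ge\frac{\nu(0,0)}{2e^2}-P^{O(1)} .
\]
There are at most $CP^{12}$ branches. Summing over them,
\[
1\ge T''\ge P^{-O(1)}\sum_pe_p^{-2}-P^{O(1)},
\]
where $p$ runs over the strong saddles such that $\gamma$ meets $\supp\chi_p$. So $|e_p|\ge P^{-O(1)}$ for each of them. Consequently $\gamma$ stays at distance at least $P^{-O(1)}$ from all strong zeros, and we conclude by Lemma~\ref{l.slow}.
\end{proof}

\subsection{Nearly periodic flows}

\begin{proof}[Proof of Proposition~\ref{p.flow}]
Assume that (a) fails. By Lemma~\ref{l.chart},
\begin{equation}\label{e.notwist}
|T'|,\,|T''|\le1/L\quad\text{at each periodic orbit $\gamma\subset S$ with $T\le P$, $\sigma(\gamma)\ge1/L$.}
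\end{equation}
The constant $c_1$ will be taken larger than all the absolute exponents that appear below.

\medskip\noindent\textbf{First step.}
We find a periodic orbit $\gamma_*\subset S$ with period $T_0\le P/2$ and $\sigma(\gamma_*)\ge P^{-19}$.

By \eqref{e.standing}, the interval $H(S)$ has length at least $1/(CN)$. By Sard's theorem, almost every level of $H$ consists of periodic orbits. The integral with respect to $E$ of the sum of their periods is at most the area of $\hat S$. So the values $E$ which carry an orbit of period greater than $P/2$ form a set of measure at most $C/N^2$. The values which are $P^{-14}$-close to $H(p)$, for some strong zero $p$, form a set of measure at most $C/N^4$. Choose a regular value in $H(S)$ outside these two sets, and an orbit $\gamma_*\subset S$ on that level. Lemma~\ref{l.slow} gives $\sigma(\gamma_*)\ge P^{-19}$.

\medskip\noindent\textbf{Second step.}
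We show that the family of $\gamma_*$ sweeps out nearly all of $S$.

Continue the family $(\gamma_E)$ in both directions as long as $\gamma_E\subset S$, $T\le P$ and $\sigma(\gamma_E)\ge1/L$. These conditions are closed and the charts of Lemma~\ref{l.chart} have uniform size, so $E$ ranges over a compact interval. On this interval \eqref{e.notwist} gives:
\begin{equation}\label{e.iso}
|T-T_0|\le C/L .
\end{equation}
In particular $T<P$. So at each end of the interval, either the orbit is a component of $\partial S$ through which the family leaves $S$, or else $\sigma(\gamma_E)=1/L$.

In the latter case, since $1/L<P^{-c_3}$, Lemma~\ref{l.saddle} shows that $\gamma_E$ is a circle $a^2+b^2=\mathrm{const}$ around a strong center. It bounds an invariant disk of diameter at most $P^{O(1)}/L$, on which $|X|\le P^{O(1)}/L<P^{-19}$. So $\gamma_*$ lies outside this disk, and the family reaches the disk from outside.

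It follows that the union of the family and of these (at most two) small disks meets $S$ in an open and closed subset of $S$. Hence it contains $S$. So $X$ has at most two zeros in $S$. By \eqref{e.iso} and the bound on the diameters, $\|\phi^{T_0}-\id\|_0\le P^{O(1)}/L$ on $S$. By \eqref{e.minperiod}, $T_0\in[1/P,P]$.

\medskip\noindent\textbf{Third step.}
We prove that $\|D\phi^t(x)\|\le P^{O(1)}$ for $x\in S$ and $|t|\le P$.

By the second step and Lemma~\ref{l.saddle}, there are two cases. If $x$ lies on an orbit with $T\le P$ and $\sigma\ge P^{-c_3}$, we use the chart given by Lemma~\ref{l.chart} with $P^{c_3}$ in place of $L$. Otherwise $x\in U_p$ for a strong center $p$. In polar coordinates on $U_p$ the flow is $(\rho,\vartheta)\mapsto(\rho,\Theta)$, where
\[
\int_\vartheta^\Theta\nu(\rho,s)\,ds=\pm2t .
\]
Hence $|\Theta-\vartheta|$, $|\partial_\vartheta\Theta|$ and $|\partial_\rho\Theta|$ are at most $P^{O(1)}$. In orthonormal polar frames the entries of $D\phi^t$ are $1$, $0$, $\rho\,\partial_\rho\Theta$ and $\partial_\vartheta\Theta$, so the bound follows.

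\medskip\noindent\textbf{Fourth step.}
It remains to bound the higher derivatives. Let $\nabla$ be the Levi-Civita connection, and consider the tensor
\[
\Gamma_t\coloneqq\phi^{t*}\nabla-\nabla=\int_0^t\phi^{s*}(\mathcal L_X\nabla)\,ds .
\]
Here $\mathcal L_X\nabla$ has rank three and is linear in the $2$-jet of $X$. For every tensor $A$ we have $\nabla(\phi^{t*}A)=\phi^{t*}(\nabla A)-\Gamma_t\cdot\phi^{t*}A$.

Let $F$ be one of the ambient coordinate functions. Applying this rule $k$ times, we write $\nabla^k(F\circ\phi^t)$ as a sum of terms, whose number depends only on $k$. Each term is an integral, over at most $k$ time variables, of a contracted product of pulled-back tensors. These tensors have total rank at most $3k$, and involve at most $2k$ derivatives of $X$ in all. By the third step, pulling back a tensor of rank $j$ multiplies its norm by at most $P^{O(1)j}$. Therefore $\|\phi^t\|_k\le CP^{O(1)k}$ on $S$, and (b) holds.
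\end{proof}

\section{Approximation of maps by slow flows}\label{s.avg}

The averaging method, in the form given by Neishtadt \cite{Ne}, approximates a map close to the identity by a flow to any order. We need a version in which the high derivatives of the map may be large. For $g\in\Diff^\infty_\Leb(S)$, put:
\[
\eta(g)\coloneqq\|g-\id\|_0 .
\]

\begin{proposition}\label{p.avg}
Fix integers $M\ge k_0$ and $r\ge4M$. Let $g\in\Diff^\infty_\Leb(S)$ be such that $\eta\coloneqq\eta(g)$ is positive and small enough in terms of $r$, and
\begin{equation}\label{e.N}
N\coloneqq\big(\eta^{-M}\|g\|_r\big)^{2/r}\le\eta^{-1/2}.
\end{equation}
Then there is a Hamiltonian $H$ as in Section~\ref{s.flows}, with constants $C_k$ depending only on $k$ and $r$, such that $g=\phi^\eta\circ u$, where:
\begin{equation}\label{e.u}
\begin{gathered}
\|u-\id\|_0\le C\eta^M,\qquad\|u-\id\|_{k_0}\le C\eta^{M/2}N^{k_0},\\
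\|u\|_s\le C(N^s+\|g\|_s)\quad\text{for all }s\ge1.
\end{gathered}
\end{equation}
\end{proposition}

Note that $N\ge\eta^{-2M/r}$ is large. We start with the approximation to first order.

\begin{lemma}\label{l.first}
If $u\in\Diff^\infty_\Leb(S)$ is $C^1$-close to the identity, then there is a Hamiltonian field $Z$ on $S$, tangent to $\partial S$, such that:
\[
\|Z-(u-\id)\|_0\le C\|u-\id\|_0\|u-\id\|_1\qand\|Z\|_k\le C\|u\|_{k+1}.
\]
\end{lemma}

\begin{proof}
Let $u_t(x)$, $t\in[0,1]$, be the short geodesic from $x$ to $u(x)$. Define a $1$-form by
\[
\lambda_x(\xi)\coloneqq\int_0^1\omega\big(\partial_tu_t(x),Du_t(x)\xi\big)\,dt .
\]
Then $d\lambda=u^*\omega-\omega=0$. Since $\partial S$ is geodesic, each $u_t$ preserves it, so $\lambda$ vanishes on vectors tangent to $\partial S$. The boundary circles generate $H_1(S)$, so $\lambda$ is exact. Define $Z$ by $i_Z\omega=\lambda$. The first estimate follows from the formula for $\lambda$. The second holds because $Z$ is a fixed smooth function of the $1$-jet of $u$.
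\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.avg}]
Let $W\coloneqq\|g\|_r$. By \eqref{e.interp} and \eqref{e.N}, if $\epsilon\ge\eta^M$ and $r/2\le r'\le r$, then:
\begin{equation}\label{e.rule}
\|v\|_0\le C\epsilon,\quad\|v\|_{r'}\le CW\quad\Longrightarrow\quad\|v\|_k\le C\epsilon N^k\ \text{ for }k\le r' .
\end{equation}
Let $\phi_Y$ denote the time-one map of a field $Y$, and let $\epsilon_j\coloneqq\eta^{1+j/2}$. For $0\le j\le2M-2$ we construct Hamiltonian fields $Y_j$ on $S$, tangent to $\partial S$, such that $u_j\coloneqq\phi_{Y_j}^{-1}\circ g$ satisfies:
\[
\|Y_j\|_0\le C\eta,\qquad\|u_j-\id\|_0\le C\epsilon_j,\qquad\|Y_j\|_{r-j}+\|u_j\|_{r-j}\le CW .
\]
Start with $Y_0\coloneqq0$. Given $Y_j$, let $Z$ be the field associated to $u_j$ by Lemma~\ref{l.first}, and put $Y_{j+1}\coloneqq Y_j+Z$. By \eqref{e.rule} we have $\|Y_j\|_1\le C\eta N$ and $\|u_j-\id\|_1+\|Z\|_1\le C\epsilon_jN$. The integral equations of the flows give, in the $C^0$ norm:
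\begin{align*}
\phi_{Y_j+Z}-\phi_{Y_j}&=Z+O\big(\|Z\|_1\|Y_j+Z\|_0+\|Y_j\|_1\|Z\|_0\big),\\
\phi_{Y_j}\circ u_j-\phi_{Y_j}&=u_j-\id+O\big(\|Y_j\|_1\|u_j-\id\|_0\big).
\end{align*}
Subtracting, we get $\|\phi_{Y_{j+1}}-g\|_0\le C\epsilon_j\eta N\le C\epsilon_{j+1}$. The $C^{r-j-1}$ bounds follow from Lemma~\ref{l.first}, \eqref{e.comp} and \eqref{e.flow}. This completes the induction, which ends with an error $C\eta^M$.

Let $K$ be a Hamiltonian of the last field, chosen so that $\|K\|_1\le C\eta$. By \eqref{e.smooth}, its smoothing $\tilde K\coloneqq\Pi_NK\in C^\infty(\hat S)$ satisfies:
\[
\|\tilde K-K\|_{C^1(S)}\le CWN^{-r/2}=C\eta^M\qand\|\tilde K\|_{k+1}\le C\eta N^k\quad\text{for all }k\ge0 .
\]
On each boundary circle $\Gamma$ the function $K$ equals a constant $K_\Gamma$. We subtract from $\tilde K$ the function $\chi_\Gamma\cdot(\tilde K\circ\pi_\Gamma-K_\Gamma)$, where $\pi_\Gamma$ is the projection onto $\Gamma$ and $\chi_\Gamma$ is a fixed cutoff equal to $1$ near $\Gamma$. This makes $\tilde K$ constant on $\Gamma$, and both estimates remain true.

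Let $H\coloneqq\tilde K/\eta$. Then $\|\phi^\eta-g\|_0\le C\eta^M$. Since $\|g-\id\|_0=\eta$, it follows that $\max_S|X|\ge1/2$. So \eqref{e.standing} holds, as does the first estimate in \eqref{e.u}. The third follows from \eqref{e.comp} and \eqref{e.flow}. Together with \eqref{e.rule} it gives $\|u\|_{2k_0}\le CN^{2k_0}$, and then the second follows from \eqref{e.interp}.
\end{proof}

\section{Twist versus rigidity for conservative maps}\label{s.iter}

\subsection{Coming back closer to the identity}

We fix the following absolute constants:
\begin{equation}\label{e.constants}
b\coloneqq5c_1,\qquad m\coloneqq4b+3,\qquad\delta\coloneqq1/(14c_1).
\end{equation}

\begin{proposition}\label{p.step}
There is an absolute integer $M\ge\max(k_0,3m+1)$ such that, for every $r\ge4M$, the following holds. Let $g\in\Diff^\infty_\Leb(S)$ be a map which is not twisting. Assume that $\eta\coloneqq\eta(g)$ is positive and small enough in terms of $r$, and that the number $N$ of \eqref{e.N} satisfies $N\le\eta^{-\delta}$. Then there is $q\ge1$ such that:
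\[
\eta(g^q)\le\eta^{m-1}\qand\|g^q\|_s\le C_{r,s}\,\eta^{-2m}N^{bs}\|g\|_s\quad\text{for all }s\ge1 .
\]
\end{proposition}

\begin{proof}
Write $g=\phi^\eta\circ u$ as in Proposition~\ref{p.avg}. Note that $\Lambda=N^{c_1}\le\eta^{-1/14}$. We apply Proposition~\ref{p.flow} with $L\coloneqq\eta^{-3m}$.

\medskip\noindent\textbf{First step.}
We exclude alternative (a). Suppose that it holds, with a chart $\Phi$. On $\T\times[-\ell/2,\ell/2]$ consider:
\[
G\coloneqq\Phi^{-1}\circ g\circ\Phi=R_{\eta\Omega}\circ(\Phi^{-1}\circ u\circ\Phi).
\]
By \eqref{e.u}, if $M$ is large then $G$ is well defined and $\|G-R_{\eta\Omega}\|_{k_0}\le\eta^{M/2}L^{O(1)}$. The curve $\Phi(\T\times\{0\})$ separates $S$, and $u$ is conservative and close to the identity. So the signed area between this curve and its image vanishes, which means that $G$ is exact. We fix $M$ so large that Lemma~\ref{l.twist} applies to $G$, with $L^{c_2+1}$ in place of $L$. Then $g$ is twisting, contrary to our hypothesis. So (b) holds.

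\medskip\noindent\textbf{Second step.}
We control the flow for a long time. Let $Q\coloneqq\eta^{-m}$ and $w\coloneqq\phi^{T_0}$. By (b) and \eqref{e.interp},
\[
\|w^{\pm1}-\id\|_1\le C\Lambda^{3/2}\eta^{3m/2}\le1/Q .
\]
By \eqref{e.prod}, for $|n|\le Q$ we have $\|w^n\|_1\le C$ and $\|w^n\|_s\le CQ\Lambda^s$. If $|t|\le Q\eta$, then $\phi^t=\phi^{t'}\circ w^n$ with $|t'|\le T_0$ and $|n|\le Q$. So \eqref{e.comp} gives:
\begin{equation}\label{e.long}
\|\phi^t\|_1\le C\Lambda\qand\|\phi^t\|_s\le CQ\Lambda^{s+1}\quad\text{for }|t|\le Q\eta .
\end{equation}

\medskip\noindent\textbf{Third step.}
By Dirichlet's principle there are integers $p$ and $1\le q\le Q$ such that $|q\eta-pT_0|\le T_0/Q$. Then $|p|\le Q$. We write:
\[
g^q=\phi^{q\eta}\circ v_{q-1}\circ\dots\circ v_0,\qquad\text{where }v_j\coloneqq\phi^{-j\eta}\circ u\circ\phi^{j\eta}.
\]
By \eqref{e.u}, \eqref{e.long} and \eqref{e.comp},
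\[
\|v_j-\id\|_0\le C\Lambda\eta^M\qand\|v_j\|_s\le CQ\Lambda^{3s}\|u\|_s .
\]
Since $\phi^{q\eta}=\phi^{q\eta-pT_0}\circ w^p$, the first of these bounds yields:
\[
\eta(g^q)\le CT_0/Q+Q\Lambda/L+CQ\Lambda\eta^M\le\eta^{m-1}.
\]
As $\|u\|_2\le C$, interpolation gives $Q\|v_j-\id\|_1\le C(\Lambda^7\eta^{M-3m})^{1/2}\le1$. So we may apply \eqref{e.prod} to the maps $v_j$. With \eqref{e.comp}, \eqref{e.long} and \eqref{e.u} we obtain:
\[
\|g^q\|_s\le CQ^2\Lambda^{4s}\|u\|_s\le CQ^2\Lambda^{5s}\|g\|_s .\qedhere
\]
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{t.dicho}]
If $0<\eta(g)<1$, define $a_s(g)\ge0$ by $\|g\|_s=\eta(g)^{-a_s(g)}$. Put:
\[
B\coloneqq\frac{2m+1+2bM}{m-1},\qquad\text{and fix an integer}\quad r_0>\frac{4B+4M+6}{\delta}.
\]
For $r\ge r_0$, we say that $g$ is \emph{$r$-admissible} if $a_r(g)\le\delta r/2-M$ and $\eta(g)$ is smaller than a threshold $\eta_r$. The first condition means exactly that $N\le\eta(g)^{-\delta}$. We choose $\eta_r\le1/C_{r,r}$ small enough for Proposition~\ref{p.step}.

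Suppose that $g$ is $r$-admissible, and neither twisting nor periodic. If $\eta(g)\le1/C_{r,s}$, then the iterate given by that proposition satisfies:
\begin{equation}\label{e.rec}
a_s(g^q)\le\frac{a_s(g)+2m+1+2b\,(a_r(g)+M)\,s/r}{m-1}.
\end{equation}
For $s=r$, by \eqref{e.constants}, this reads $a_r(g^q)\le a_r(g)/2+B$. Since $2B\le\delta r/2-M$, the map $g^q$ is again $r$-admissible. Repeating, we get a sequence of iterates $g_n$ of $g$ such that:
\begin{equation}\label{e.limit}
\eta(g_n)\to0\qand\limsup_{n\to\infty}a_r(g_n)\le2B .
\end{equation}

Let $\cV$ be a $C^{r_0}$-open neighborhood of the identity whose elements, except the identity itself, are $r_0$-admissible. Let $\cU$ be the set of maps which have a positive iterate in $\cV$. This set is open and contains all rigid maps.

Let $f\in\cU$ be a map which is not twisting, and let us prove that it is rigid. We may assume that it is not periodic. Then it has iterates $g_n$ satisfying \eqref{e.limit} with $r=r_0$. Fix any $s\ge r_0$. Inequality \eqref{e.rec} applies to $g_n$ for large $n$, and gives:
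\[
\limsup_{n\to\infty}a_s(g_n)\le\frac{2m+1+2b(2B+M)s/r_0}{m-2}\le3+\frac{(2B+M)s}{r_0}<\frac{\delta s}2-M .
\]
So some $g_n$ is $s$-admissible, and we may restart the construction from it with $r=s$. We obtain iterates $g'_n$ of $f$ with $\eta(g'_n)\to0$ and $a_s(g'_n)\le2B+1$. By \eqref{e.interp},
\[
\|g'_n-\id\|_k\le C\,\eta(g'_n)^{1-(2B+2)k/s}\to0\qquad\text{if }k<s/(2B+2).
\]
As $B$ does not depend on $s$, and $s$ is arbitrary, $f$ has positive iterates in every $C^\infty$-neighborhood of the identity. Since $f$ is not periodic, their exponents are unbounded. So $f$ is rigid.

Finally, suppose that $f$ is twisting and that $f^{n_j}\to\id$ with $n_j\to\infty$. Take an $f^n$-invariant annulus whose boundary curves have rotation numbers $\alpha\ne\beta$. For large $j$, some lift of $f^{nn_j}$ to the universal cover of this annulus moves the angle by less than $1/4$ everywhere. So $n_j|\alpha-\beta|\le1/2$, which is absurd.
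\end{proof}

\subsection{Absence of mixing}

\begin{proof}[Proof of Theorem~\ref{t.nomix}]
Rotations are rigid, so they belong to the set $\cU$ of Theorem~\ref{t.dicho}. Let $f\in\cU$.

Suppose that $f$ is twisting. There are uncountably many $f^n$-invariant curves in the family, so two of them bound an $f^n$-invariant closed annulus $A$ of area less than $\Leb(S)/n$. Then $\bigcup_{0\le j<n}f^j(A)$ is a proper closed invariant set with non-empty interior. Hence $f$ is neither transitive nor ergodic. On each curve, $f^n$ is a uniquely ergodic $C^1$ circle diffeomorphism, so the Lyapunov exponent in the tangent direction is zero. Since $f$ is conservative, both exponents vanish almost everywhere on the union of the curves.

Suppose now that $f^{n_j}\to\id$. If $U$ and $U'$ are open sets with disjoint closures, then $f^{n_j}(U)\cap U'=\emptyset$ for large $j$. So $f$ is not topologically mixing. Moreover $n_j^{-1}\log\|Df^{n_j}\|_0\to0$. This quantity bounds the mean of the top Lyapunov exponent, and twice this quantity bounds the topological entropy. So both vanish.
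\end{proof}

\section{Geodesic flows near the round sphere}\label{s.geod}

\subsection{Averaging of contact forms}

Let $\Sigma$ be the unit cotangent bundle of the round sphere, $\alpha_0$ its Liouville form and $\xi$ its Reeb field. The flow of $\xi$ is $2\pi$-periodic. Its orbits are the fibers of the map $\varpi\colon\Sigma\to\Sph$ which sends an oriented great circle to its pole. We orient $\Sph$ so that $d\alpha_0=-\varpi^*\omega$.

The involution $\iota(x,p)\coloneqq(x,-p)$ satisfies $\iota^*\alpha_0=-\alpha_0$ and covers the antipodal map. A function $F$ on $\Sigma$ is \emph{even} if $F\circ\iota=F$. By radial projection, the geodesic flow of a reversible Finsler metric is conjugate to the Reeb flow of $e^F\alpha_0$, where $F$ is even. The function $F$ is small when the metric is close to the round one. Adding a constant to $F$ only changes the unit of time.

We write $F=\bar F+\tilde F$, where $\bar F$ is the average of $F$ along the fibers. By averaging the smoothing operators $\Pi_N$ on $\Sigma$, we may assume that they commute with $\iota$ and with the flow of $\xi$.

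\begin{lemma}\label{l.contact}
Let $F$ be even, with $\|F\|_1\le1$ and $N^2\|\tilde F\|_0\le1$. Then there are a diffeomorphism $\psi$ of $\Sigma$ and an even function $F^+$ such that $\psi^*(e^F\alpha_0)=e^{F^+}\alpha_0$ and:
\begin{gather*}
\|\psi-\id\|_1\le CN^2\|\tilde F\|_0,\qquad\|F^+\|_r\le CN\|F\|_r,\\
\|F^+-\bar F\|_0\le CN\|F\|_1\|\tilde F\|_0+CN^{-r}\|F\|_r .
\end{gather*}
\end{lemma}

\begin{proof}
Let $G$ be the solution of $\xi G=-\Pi_N\tilde F$ with $\bar G=0$. Then $G\circ\iota=-G$. Let $Z$ be the contact vector field with $\alpha_0(Z)=G$. It is $\iota$-invariant, and it satisfies $\mathcal L_Z\alpha_0=(\xi G)\alpha_0$ and $\|Z\|_k\le C\|\Pi_N\tilde F\|_{k+1}$. Let $(\psi^t)_t$ be its flow and $\psi\coloneqq\psi^1$. Then:
\[
F^+=F\circ\psi-\int_0^1(\Pi_N\tilde F)\circ\psi^t\,dt .
\]
In particular $\|F^+-\bar F\|_0\le C\|F\|_1\|Z\|_0+\|\tilde F-\Pi_N\tilde F\|_0$. The estimates now follow from \eqref{e.comp}, \eqref{e.flow} and \eqref{e.smooth}.
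\end{proof}

\subsection{Periodicity or invariant tori}

\begin{proof}[Proof of Theorem~\ref{t.geod}]
Let $\delta$ be as in \eqref{e.constants}. Fix a large absolute integer $M$, to be specified in the last step, and then an integer $r$ which is large in terms of $M$. Call a pair $(F,\eta)$ \emph{good} if $F$ is even, $\|F\|_0\le\eta$ and $\|F\|_r\le1/\eta$. We prove the conclusion for the Reeb flow of $e^F\alpha_0$ whenever $(F,\eta)$ is good and $\eta$ is small enough.

\medskip\noindent\textbf{First step.}
Let $N\coloneqq\eta^{-\delta}$ and $F_0\coloneqq F$. Define $F_{j+1}\coloneqq F_j^+$ by Lemma~\ref{l.contact}. We claim that for $0\le j\le2M$:
\begin{equation}\label{e.Fj}
\|F_j\|_0\le2\eta,\qquad\|F_j\|_r\le CN^j/\eta,\qquad\|F_{j+1}-\bar F_j\|_0\le\eta^{1+3(j+1)/4}.
\end{equation}
Indeed, as $r$ is large, the first two bounds and \eqref{e.interp} give $\|F_j\|_1\le C\eta N$. The lemma then yields:
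\[
\|F_{j+1}-\bar F_j\|_0\le C\eta N^2\|\tilde F_j\|_0+CN^{j-r}/\eta .
\]
Since $\|\tilde F_0\|_0\le2\eta$ and $\|\tilde F_{j+1}\|_0\le2\|F_{j+1}-\bar F_j\|_0$, the claim follows by induction.

Suppose that $\osc\bar F\le\eta^{3/2}$. After subtracting from $F_1$ a constant of size at most $\eta$, we get a good pair $(F_1,\eta^{4/3})$, and we start again with it.

Suppose that this happens forever. Then we get diffeomorphisms $\Psi_n$, which by \eqref{e.prod} are uniformly Lipschitz, and a convergent sequence $\lambda_n\to\lambda>0$, such that $\lambda_n^{-1}\Psi_n^*(e^F\alpha_0)\to\alpha_0$ in the $C^2$ norm. The time-$2\pi$ maps of the Reeb flows of these forms tend to the identity. Hence the time-$2\pi\lambda$ map of the original flow is the identity. So the flow is periodic, and it is neither transitive nor ergodic.

From now on we may therefore assume that $\osc\bar F>\eta^{3/2}$.

\medskip\noindent\textbf{Second step.}
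Let $h\coloneqq\exp(-\bar F_{2M})$, regarded as a function on $\Sph$, and let $\epsilon\coloneqq\|dh\|_0$. By \eqref{e.Fj} we have $\osc h\ge\eta^{3/2}/2$, so that $\eta^{3/2}/C\le\epsilon\le C\eta N$. As $r$ is large, \eqref{e.Fj} and \eqref{e.interp} give $\|dh\|_k\le C\epsilon N^k$ for $k\le k_1$, and also:
\[
e^{F_{2M}}=1/h+\zeta,\qquad\text{where }\|\zeta\|_{k_1}\le\eta^M .
\]
So Proposition~\ref{p.flow} applies to $H\coloneqq h/\epsilon$ on $S=\Sph$, with $L\coloneqq1/\eta$. (The constants $C_k$ with $k>k_1$ play no role here.) The function $H$ is non-constant and invariant under the antipodal map, so it has at least four critical points. This excludes (b). Hence there is a chart $\Phi$ of size $\eta^{-c_2}$ in which $h=h(I)$ satisfies $|h''(0)|\ge\eta^{O(1)}$. By \eqref{e.minperiod}, $|h'|\le\epsilon N^2$ is small, and so is $|h-1|$.

\medskip\noindent\textbf{Third step.}
We trivialize $\varpi$ over the chart. Lift the circle $I=0$ to a closed curve along which $\alpha_0=c\,d\theta$, where $c$ is a constant with $|c|\le\pi$. Then lift the segments $\theta=\mathrm{const}$ tangentially to $\ker\alpha_0$, and let $t\in\R/2\pi\Z$ be the time along $\xi$. In these coordinates:
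\[
\alpha_0=dt+(I+c)\,d\theta .
\]
This formula determines the differential of the trivialization from that of $\Phi$. So its derivatives up to order $k_0+4$ are at most $\eta^{-O(1)}$.

Put $w\coloneqq1/h+\zeta$ and $J\coloneqq(I+c)\,w$. Then $\partial_IJ$ is close to $1$, so $(\theta,J,t)$ are coordinates, in which our contact form is $J\,d\theta+w\,dt$. Its Reeb orbits, parametrized by $t$, solve the Hamiltonian system
\[
\dot\theta=-\partial_Jw,\qquad\dot J=\partial_\theta w .
\]
For $\zeta=0$, the function $w$ becomes a function $w_0(J)$, and:
\[
-w_0'(J)=\frac{h'}{h-(I+c)h'},\qquad\frac{d}{dI}\,\frac{h'}{h-(I+c)h'}=\frac{h\,h''}{(h-(I+c)h')^2}.
\]
Thus $|w_0''|\ge\eta^{O(1)}$ at the point corresponding to $I=0$. Moreover $\|w_0\|_{k_0+3}\le\eta^{-O(1)}$ and $\|w-w_0\|_{k_0+2}\le\eta^{M-O(1)}$.

The flow of the unperturbed system is $R_{-tw_0'}$. Conjugating the full system by it, we get a vector field of $C^{k_0}$ norm at most $\eta^{M-O(1)}$. So, on a smaller annulus, the return map to $\{t=0\}$ is an exact embedding which is $\eta^{M-O(1)}$-close to $R_{-2\pi w_0'}$ in the $C^{k_0}$ norm. If $M$ is large enough, Lemma~\ref{l.twist} provides a KAM family for an iterate of this return map.

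The orbits of its curves are invariant tori which fill a set of positive Liouville measure. The orbit of a thin annulus between two of the curves is a proper closed invariant set with non-empty interior. So the flow is neither transitive nor ergodic.
\end{proof}

\appendix
\section{Standard inequalities}\label{s.app}

The following facts hold on any compact manifold, possibly with boundary; see \cite[Appendix~A]{Ho}. The constants depend only on the manifold and on the orders of differentiability. For a vector-valued function $v$ and a diffeomorphism $g$:
\begin{align}
\|v\|_k&\le C\|v\|_0^{1-k/s}\|v\|_s^{k/s}&&(0\le k\le s),\label{e.interp}\\
\|v\circ g\|_s&\le C\big(\|v\|_s\|g\|_1^s+\|v\|_1\|g\|_s\big)&&(s\ge1).\label{e.comp}
\end{align}
Let $Y$ range over a $C^1$-bounded set of vector fields tangent to the boundary. Then \eqref{e.comp} and Gronwall's lemma show that the flow of $Y$ satisfies:
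\begin{equation}\label{e.flow}
\|\phi_Y^t-\id\|_s\le C\|Y\|_s\qquad(|t|\le1).
\end{equation}
The discrete analogue is the following, for diffeomorphisms $g_1,\dots,g_n$:
\begin{equation}\label{e.prod}
\sum_i\|g_i-\id\|_1\le1\quad\Longrightarrow\quad\|g_n\circ\dots\circ g_1-\id\|_s\le C\sum_i\|g_i-\id\|_s ,
\end{equation}
where $C$ does not depend on $n$. To prove it, let $G_i\coloneqq g_i\circ\dots\circ g_1$ and apply \eqref{e.comp} to $G_{i+1}-G_i=(g_{i+1}-\id)\circ G_i$. Then use the discrete Gronwall lemma, first for $s=1$ and then for general $s$. The same proof works for embeddings, wherever the compositions are defined.

Finally, there are linear smoothing operators $\Pi_N$, $N\ge1$, such that for all $j,k\ge0$:
\begin{equation}\label{e.smooth}
\|\Pi_Nv\|_{j+k}\le CN^k\|v\|_j\qand\|v-\Pi_Nv\|_j\le CN^{-k}\|v\|_{j+k}.
\end{equation}
For functions on $S$ we first apply Seeley's extension operator \cite{Se}, so that $\Pi_Nv$ is defined on $\hat S$ and the first inequality holds there.

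\end{document}
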